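\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\oo}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\LL}{\mathscr L}
\newcommand{\HH}{\mathbf H}
\newcommand{\m}{\mathfrak m}
\newcommand{\ol}{\overline}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
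\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[A criterion for minimal reduction]{On the N\'eron--Ogg--Shafarevich criterion for ordinary irreducible symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a N\'eron--Ogg--Shafarevich criterion, with canonical singularities allowed, for ordinary irreducible symplectic varieties over $p$-adic fields. It applies in every dimension and to every deformation type with $b_2\geq5$, provided that $p$ exceeds a bound depending only on the dimension and is prime to the degree of some polarization. The main tool is a purity theorem for families with trivial canonical bundle in mixed characteristic. Neither resolution of singularities nor semistable reduction is assumed.
\end{abstract}
\maketitle

\section{Introduction}

By the criterion of N\'eron, Ogg and Shafarevich, an abelian variety over a $p$-adic field has good reduction exactly when its first $\ell$-adic cohomology is unramified. In this paper we prove an analogue for ordinary irreducible symplectic varieties, in which the reduction may have canonical singularities.

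Takamatsu \cite{Ta} and Fu--Li--Takamatsu--Zou \cite{FLTZ}, extending work of Andr\'e \cite{An}, proved the Shafarevich conjecture for irreducible symplectic varieties of a fixed deformation type with $b_2\geq 5$. They treat two conditions separately: the existence of an integral model, and the unramifiedness of $H^2$. The first implies the second, and the question is whether one can go back. Over a complex disc, Koll\'ar--Laza--Sacc\`a--Voisin \cite{KLSV} showed that one can, after a base change. They use the minimal model program to find a limit with canonical singularities, and then resolve it simultaneously. In mixed characteristic there are criteria for K3 surfaces by Matsumoto \cite{Mat} and Liedtke--Matsumoto \cite{LM}, which rely on semistable reduction. In higher dimension, Yang \cite{Ya} constructed integral moduli spaces for the $K3^{[n]}$-type. We know of no earlier result that produces a model from the Galois representation for an arbitrary deformation type.

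Let $K$ be a finite extension of $\Q_p$, and $X$ an irreducible symplectic variety of dimension $2n$ over $K$. Cohomology with $\ell$-adic or $p$-adic coefficients is \'etale cohomology. We call $X$ \emph{ordinary} if an open subgroup of the inertia group fixes a nonzero vector of $H^2(X_{\ol K},\Q_p)$. An \emph{ordinary minimal model} of $X$ is a flat projective $\oo_K$-scheme $\X$ with generic fiber $X$ such that
\begin{itemize}
\item $\X$ is Gorenstein and $\omega_{\X/\oo_K}\simeq\oo_\X$;
\item the geometric special fiber $X_0$ is normal and Frobenius split, has canonical singularities, and has a symplectic form on its smooth locus;
\item the map $H^{2n}(X_0,\Q_p)\to H^{2n}(Y,\Q_p)$ is nonzero for some smooth projective alteration $Y\to X_0$.
\end{itemize}
Here canonical means that a generator of $\omega_{X_0}$ has no pole along any prime divisor of any normal proper birational model.

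\begin{theorem}\label{main}
For every $n$ there is an integer $p_0$ with the following property. Let $p>p_0$ and $\ell\neq p$ be primes, and $K$ a finite extension of $\Q_p$. Let $X$ be an irreducible symplectic variety of dimension $2n$ over $K$ with $b_2\geq5$, and $\LL$ an ample line bundle with $p\nmid(\LL^{2n})$. The following are equivalent.
\begin{enumerate}
\item[(a)] $X$ is ordinary, and $H^2(X_{\ol K},\Q_\ell)$ is potentially unramified.
\item[(b)] $X$ has an ordinary minimal model over a finite extension of $K$.
\end{enumerate}
The model can be chosen so that a power of $\LL$ extends to an ample line bundle.
\end{theorem}

The bound $p_0$ does not depend on the degree of $\LL$. The theorem therefore concerns infinitely many moduli spaces at once, and it does not follow by spreading out from characteristic $0$.

Without the ordinarity assumption we still obtain a model with trivial canonical bundle. In this case we control the singularities only for the total space of a family.

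\begin{theorem}\label{main2}
Let $p,\ell,X,\LL$ be as in Theorem \ref{main}, and suppose that $H^2(X_{\ol K},\Q_\ell)$ is potentially unramified. After a finite extension of $K$, there is a flat projective Gorenstein morphism
\[
\Y\to\Spec\oo_K[[t_1,\dots,t_{b_2-3}]]
\]
with trivial relative canonical bundle, whose restriction to $t=0$ is a model of $X$. The base is a completed local ring of the integral canonical model of the period space. The morphism is smooth over the generic point of the special fiber of the base, and the reduction of $\Y$ modulo the maximal ideal of $\oo_K$ is strongly $F$-regular.
\end{theorem}

Both results come from a statement about arbitrary families with trivial canonical bundle. Let $\oo$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$ and perfect residue field $k$. For $N\geq1$ put
\[
R=\oo[[t_1,\dots,t_N]],\qquad R_0=R/\pi,\qquad F=\Frac R_0.
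\]
Let $\m$ be the maximal ideal of $R_0$, and $\ord$ the $\m$-adic order.

\begin{theorem}[Purity]\label{purity}
Let $U\subset\Spec R$ be an open subset whose complement has codimension at least $2$. Let $\X\to U$ be a flat projective morphism with a relatively ample line bundle $\LL$, whose geometric fibers are connected, normal and Gorenstein of dimension $d\geq1$. Suppose that $\omega_{\X/U}$ has a generator $\Omega$, and that the fiber $Z$ over $\Spec F$ is smooth. Let $\xi\in H^d(Z,\oo_Z)$ be dual to $\Omega$, and define the Hasse invariant $H\in F$ by $\mathrm{Frob}(\xi)=H\xi$. Assume that
\[
H\in R_0\qquad\text{and}\qquad\ord H<p-1.
\]
Then $\X$ extends to a flat projective Gorenstein $R$-scheme $\Y$ with $\omega_{\Y/R}\simeq\oo_\Y$, on which a power of $\LL$ extends to an ample line bundle. The scheme $\Y\otimes_RR_0$ is strongly $F$-regular. If $H$ is a unit, the closed fiber is Frobenius split.
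\end{theorem}

For abelian schemes, extension across codimension $2$ was studied by Vasiu--Zink \cite{VZ}, and it fails in general. See \cite{Ga} for applications to families of K3 surfaces whose members are already known to have good reduction. The relation between the order of the Hasse invariant and $F$-singularities appears, for hypersurfaces, in \cite{BS}.

\begin{remark}
We do not prove that $X$ has a smooth model, and we do not prove that the special fiber is canonical in the non-ordinary case. See Section \ref{remarks}.
\end{remark}

The strategy is as follows. The hyperk\"ahler SYZ theorem \cite{EM,OA} lets us realize every polarization type on one of finitely many complex varieties, in a way that survives reduction modulo all large primes. This gives the universal family in codimension $1$ on the integral model of the Shimura variety. Theorem \ref{purity} extends it to the remaining points, and a weight argument controls the singularities of the ordinary fibers.

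To prove Theorem \ref{purity} we show that $A=\bigoplus_m H^0(\X,\LL^m)$ is finitely generated. There are two difficulties. First, the Frobenius trace exists only modulo $\pi$, and it is not clear that it preserves $A/\pi A$. We deduce this from Bhatt's vanishing theorem \cite{Bh}, following the lifting arguments of \cite{MS,BMP,TY}. Second, no minimal model program is available. Instead we construct matrix roots of a section of large degree, with small denominators, and obtain an equation of integral dependence from a vanishing determinant. A connection between Frobenius splittings and finite generation was proposed by Datta--Schwede--Tucker \cite{DST}, who established it for monoid algebras.

Section \ref{moduli} constructs the family in codimension $1$. Section \ref{fg} contains the finite generation argument, and Section \ref{secpurity} proves Theorem \ref{purity}. Theorems \ref{main} and \ref{main2} are proved in Section \ref{proof}. Section \ref{remarks} discusses what remains open.

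\section{Moduli of irreducible symplectic varieties}\label{moduli}

We fix $n$. All irreducible symplectic manifolds have dimension $2n$ and $b_2\geq5$. We write $(\ ,\ )$ for the Beauville--Bogomolov pairing and $\mathfrak M_\Lambda$ for the moduli space of $\Lambda$-marked manifolds. We use three facts from complex geometry.
\begin{enumerate}
\item[(C1)] Nef line bundles are semiample, and there are finitely many deformation types. See \cite[Theorem 1.1 and Corollary 1.3]{EM}, and also \cite{OA,EFGMS}.
\item[(C2)] In a component of $\mathfrak M_\Lambda$, the manifolds with a given period correspond bijectively, through their K\"ahler cones, to the chambers of the positive cone. The walls are orthogonal to integral $(1,1)$-classes of bounded negative square \cite{Mar,AV1,AV2}.
\item[(C3)] $\mathfrak M_\Lambda$ has finitely many components \cite{Mar}. The finite group of automorphisms acting trivially on $H^2$ is a deformation invariant \cite[Theorem 2.1]{HT}.
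\end{enumerate}
Thus only finitely many lattices $\Lambda$ occur. Let $c$ be a common bound for the numbers of components and the orders of the groups in (C3).

Let $h\in\Lambda$ be primitive with $(h,h)>0$, and let $D^+$ be one of the two components of the period domain of $h^\perp$. A component of $\mathfrak M_\Lambda$ is \emph{$h$-positive} if $h$ lies in the positive cone of its members with period in $D^+$.

\begin{lemma}\label{lattice}
There are finitely many pairs $v,w\in\Lambda$ with $(v,v)=0$ and $(v,w)>0$ such that every $h$ as above is $\mathrm O(\Lambda)$-equivalent to $w+av$, for one of these pairs and some $a\in\Z$.
\end{lemma}

\begin{proof}
By Meyer's theorem $\Lambda$ is isotropic, so its isotropic vectors generate a sublattice $\Lambda'$ of finite index. Put $m=[\Lambda^\vee:\Lambda']$. Since $h$ is primitive, $m\in(h,\Lambda')$. Hence, for each prime $l$, the pairing of $h$ with some isotropic vector divides $m$ in $\Z_l$. The equations
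\[
(x,x)=0,\qquad(h,x)=m
\]
are therefore solvable in every $\Lambda\otimes\Z_l$. After projection to $h^\perp\otimes\Q$, they ask for a representation of $-m^2/(h,h)$, with congruence conditions, by an indefinite form in at least four variables. By \cite[Chapter 9, Theorem 1.5]{Ca} they have a solution in $\Lambda$. So there is a primitive isotropic $v$ with $0<(h,v)\leq m$.

Primitive isotropic vectors form finitely many orbits, so we may fix $v$. For $u\in2(v^\perp\cap\Lambda)$, the Eichler transvection
\[
x\mapsto x+(x,v)u-(x,u)v-\tfrac12(u,u)(x,v)v
\]
preserves $\Lambda$ and changes $h$ by $(h,v)u$ modulo $\Z v$. These isometries move $h$ into a fixed finite subset of $\Lambda/\Z v$.
\end{proof}

\begin{lemma}\label{test}
There are finitely many complex irreducible symplectic varieties, each with an ample class $h_0$ and a semiample class $v$, with the following property. For every $(\Lambda,h,D^+)$ there is $z_0\in D^+$ such that each $h$-positive component contains one of these varieties, with period $z_0$ and with $h\in h_0+\Z_{\geq0}v$.
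\end{lemma}

\begin{proof}
The assertion is invariant under $\mathrm O(\Lambda)$, so let $h=w+av$ as in Lemma \ref{lattice}. The space $\langle v,w\rangle^\perp$ has signature $(2,b_2-4)$. Choose a period in it of Picard rank $2$. This period or its conjugate lies in $D^+$; call that one $z_0$.

An isotropic lattice of rank $2$ has only finitely many vectors of a given nonzero square. By (C2), each $h$-positive component has a member with period $z_0$ on which $v$ is nef and $w+a_0v$ is ample, for some $a_0$ independent of $a$. The class $v$ is semiample by (C1). This treats all $a\geq a_0$. Since $(h,h)>0$, only finitely many $a$ remain. For each of them and each $D^+$, take a period of Picard rank $1$, with $h_0=h$ and $v=0$.
\end{proof}

Put
\[
\mathbb K=\{g\in\mathrm{SO}(\Lambda\otimes\widehat\Z)\mid gh=h,\ g\equiv1\bmod12\}.
\]
Let $\Sh$ be the Shimura variety of $\mathrm{SO}(h^\perp)$ of level $\mathbb K$, and $M$ the stack of oriented polarized irreducible symplectic varieties with a level $\mathbb K$-structure modelled on $(\Lambda,h)$. The period map $M\to\Sh$ is \'etale and defined over $\Q$ \cite[Theorem 4.5.2]{Bi}; see also \cite[Section 2]{Ta}. Let $\HH_\ell$, $\HH_p$, $\HH_\dR$ be the sheaves on $\Sh$ attached to $h^\perp$, twisted to have weight $2$. They pull back to the primitive second cohomology; for $\HH_\dR$ we need this only over $\C$.

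Let $S_\C$ be the component of $\Sh_\C$ uniformized by $D^+$, and $M_S$ its preimage in $M_\C$. The points of $M_S$ over the image of $z\in D^+$ are the marked manifolds with period $z$ on which $h$ is ample.

\begin{prop}\label{charzero}
The stack $M_S$ is open and dense in a Deligne--Mumford stack $\ol M$ which is proper and \'etale over $S_\C$, and the following hold.
\begin{enumerate}
\item The fibers have at most $c$ points, and the stabilizers have order at most $c$. The fiber over the point $z_0$ of Lemma \ref{test} consists of the varieties in that lemma.
\item The universal family extends to a flat polarized family over $\ol M$, with normal Gorenstein fibers. A local generator of $\Fil^2\HH_\dR$ defines a relative symplectic form on its smooth locus.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal N$ be the stack of polarized varieties with canonical singularities, trivial canonical bundle, $H^1(\oo)=0$, and one of the Hilbert polynomials occurring in $M_S$. It is a separated Deligne--Mumford stack of finite type (cf.\ \cite[Chapter 8]{Vi}). Let $\ol M$ be the normalization of $\mathcal N\times S_\C$ in $M_S$.

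Fix $z\in D^+$. By (C2), each $h$-positive component has a member with period $z$ on which $h$ is nef and big. Its deformations preserving $h$ are parametrized by a ball $\Delta\subset D^+$ around $z$. By the base point free and Kawamata--Viehweg theorems, the relative ample model is a flat family in $\mathcal N$, after shrinking $\Delta$. Since $\Delta$ is normal, we get an analytic section $\Delta\to\ol M$.

By (C2) these sections contain all points over very general points of $\Delta$. Their images are closed, because $\ol M$ is separated. Hence they cover the preimage of $\Delta$, and $\ol M\to S_\C$ is proper. A map between normal germs of equal dimension which has a section is an isomorphism, so $\ol M\to S_\C$ is \'etale. The bounds in (1) can now be checked at a very general point, where they follow from (C3). For $z=z_0$ we can build the sections from the varieties in Lemma \ref{test}, which gives the rest of (1). Finally, the contractions above are crepant, so they are isomorphisms over the smooth loci. This gives (2).
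\end{proof}

\subsection*{The choice of $p_0$}
Spread out the varieties of Lemma \ref{test} to smooth projective schemes over a finitely generated smooth $\Z$-algebra $\mathcal B\subset\C$. After enlarging $\mathcal B$ we may assume the following for each of them. The class $h_0$ is ample and $v$ is semiample. The Hodge cohomology is free and the Hodge--de Rham spectral sequence degenerates. There is a relative symplectic form. The pairing $H^1(T)\times H^1(\Omega^1)\to H^2(\oo)$ is perfect, and $H^2(\oo)^{\otimes n}\to H^{2n}(\oo)$ is an isomorphism.

Choose $p_0\geq\max(c,4n+2)$ so that for every prime $p>p_0$ we have $\mathcal B/p\neq0$, and the discriminants of the lattices $\Lambda$ and the Fujiki constants are $p$-adic units.

Fix $p>p_0$ and put $W=\Z_p^{\mathrm{ur}}$. Lifting a closed point of $\mathcal B/p$ with algebraically independent \'etale coordinates embeds $\mathcal B$ in $W$. We fix an isomorphism $\ol\Q_p\simeq\C$ compatible with this embedding. From now on we assume $p\nmid(h,h)$.

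The lattice $h^\perp$ is then self-dual at $p$. We use the following facts from \cite{Ki}, \cite[Section 4]{MP16} and, for (S3), \cite{MP19}.
\begin{enumerate}
\item[(S1)] $\Sh$ has a smooth integral canonical model $\mathcal S$ over $\Z_{(p)}$. A finite \'etale cover of $\mathcal S$ carries the Kuga--Satake abelian scheme and is finite over a Siegel moduli space.
\item[(S2)] The sheaf $\HH_p$ is associated with a strongly divisible filtered $F$-crystal $\HH_\cris$ extending $\HH_\dR$. On the cover in (S1), $\HH(1)$ is a direct summand of the endomorphisms of the first cohomology of the abelian scheme, compatibly in all realizations. The pairing on $\HH_\dR$ is perfect, and the Kodaira--Spencer map $T_{\mathcal S}\to\Hom(\gr^2,\gr^1)$ is an isomorphism.
\item[(S3)] $S_\C$ comes from a connected component $S$ of $\mathcal S_W$, whose special fiber is irreducible.
\end{enumerate}

Let $s$ be a local generator of $\Fil^2\HH_\dR$, and $s^*$ the dual generator of $\gr^0$. Modulo $p$, Frobenius sends $s^*$ to a nowhere vanishing horizontal section $\gamma$ of $\HH_\dR$. Put $\Ha=(\gamma,s)$. Where $\Ha\neq0$, the unit root part of $\HH_\cris$ has rank $1$ and defines a character $\chi$ of the fundamental group. By (S2), its Frobenius eigenvalues at closed points are Weil numbers of weight $2$.

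\begin{lemma}[cf.\ \cite{Og}]\label{hasse}
The function $\Ha$ has order at most $2$ at every closed point.
\end{lemma}

\begin{proof}
By (S2), the derivatives of $s$ of order at most $2$ span $\HH_\dR$. If $\Ha$ had order at least $3$ at a point, then $\gamma$ would be orthogonal to all of them there.
\end{proof}

The next proof follows the argument for K3 surfaces and the $K3^{[n]}$-type in \cite{MP15,Ya}.

\begin{prop}\label{chart}
There are an \'etale morphism $T\to S$, where $T$ has nonempty connected special fiber, and finitely many smooth polarized families $\X_i\to T$ with the following properties.
\begin{enumerate}
\item Their generic fibers define sections of $\ol M\times_{S_\C}T_\C\to T_\C$ whose images cover the source.
\item The primitive second crystalline cohomology of $\X_i$ is isomorphic to $\HH_\cris$ as a filtered $F$-crystal. Up to a constant, this isomorphism agrees with the de Rham identification in characteristic $0$.
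\item The Hodge cohomology of $\X_i$ is locally free, a generator of $\Fil^2$ is a symplectic form, and $H^2(\oo)^{\otimes n}\simeq H^{2n}(\oo)$.
\end{enumerate}
\end{prop}

\begin{proof}
Each point of $\ol M$ over $z_0$ has a smooth model over $W$, obtained from $\mathcal B$. On this model $h$ is ample, being the sum of an ample and a semiample class. As $h^{2n}$ is a unit, $c_1(h)$ is nonzero in $H^1(\Omega^1)$ of the special fiber. The polarized deformation space of the special fiber thus has a tangent space of dimension $b_2-3$. It also has a $W$-point at which its generic fiber has dimension $b_2-3$. Hence it is smooth over $W$.

We get a smooth $W$-scheme $T_i$ with a $W$-point, carrying a polarized family $\X_i$ with injective Kodaira--Spencer map on every fiber. After passing to an \'etale neighborhood, (3) holds and the level structure extends. By the extension property of $\mathcal S$, the period map extends to $T_i\to S$.

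Since $h^{2n}$ is a unit, the primitive cohomology is a direct summand. Faltings' comparison theorem and the full faithfulness of his functor in weights $[0,p-2]$ \cite[Theorems 6.2 and 2.6]{Fa} turn the isomorphism of $\Z_p$-local systems into an isomorphism of filtered $F$-crystals. Comparing Kodaira--Spencer maps shows that $T_i\to S$ is \'etale along the special fiber.

The two identifications in (2) differ by a horizontal filtered automorphism of $\HH_\dR$ on the rigid generic fiber. Suppose it multiplies $s$ by $\kappa$. Differentiating twice shows that it acts by $\kappa$ on every graded piece. Its determinant is horizontal, so $\kappa$ is constant. Since the derivatives of $s$ span, the automorphism is multiplication by $\kappa$.

The chosen $W$-points of the $T_i$ all map to $z_0$. Let $T$ be a common connected \'etale neighborhood of this point, with connected special fiber. The sections cover the fiber over $z_0$, so they cover every fiber by Proposition \ref{charzero}.
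\end{proof}

\begin{prop}\label{codimone}
Let $X$ be a point of $M_S(\ol\Q_p)$ whose period extends to $y\in S(\ol\Z_p)$, with reduction $x$. For a large finite extension $K/\Q_p$, write the completed local ring of $\mathcal S_{\oo_K}$ at $x$ as $R=\oo_K[[t_1,\dots,t_N]]$, with $y$ given by $t=0$. Then there is a family $\X\to U$ satisfying the hypotheses of Theorem \ref{purity}, with $d=2n$ and $U\supset\Spec R[1/p]$, such that:
\begin{enumerate}
\item its fiber at $y$ is $X$, with a power of its polarization;
\item its smooth locus has a relative symplectic form $\sigma$, and $\Omega=\sigma^n$;
\item $H$ is a unit multiple of $\Ha^n$;
\item if $\Ha(x)\neq0$, then $H^{2n}(Z_{\ol F},\Z_p)$ is free of rank $1$, and an open subgroup of the Galois group of $F$ acts on it through $\chi^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Psi=\Spec(\oo^{\mathrm{sh}}_{S,x}\otimes_W\ol\Q_p)$. By local acyclicity of smooth morphisms \cite[Expos\'e XV]{SGA}, $\Psi$ has no nontrivial connected Galois cover of degree prime to $p$, and no higher cohomology with constant finite coefficients of order prime to $p$. Note that $p\nmid c!$. Hence the coarse space of the pullback of $\ol M$ to $\Psi$ is a split cover. Over each sheet we have a gerbe for a group $G$ of order at most $c$. Its band is constant, because $p\nmid|\mathrm{Out}(G)|$. It is neutral, because $H^2$ of $\Psi$ with coefficients in the center of $G$ vanishes. So there is a section through $X$.

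This section spreads out to the generic fiber $S'_K$ of an \'etale neighborhood $S'$ of $x$ in $\mathcal S_{\oo_K}$, for some $K$. We may assume that the special fiber of $S'$ is irreducible, with generic point $\eta$, and that $s$ is defined on $S'$. We obtain a flat polarized family over $S'_K$.

Let $V$ be the strict henselization of $\oo_{S',\eta}$. By (S3), the morphism $\Spec V\to S$ lifts to $T$. By Proposition \ref{chart}(1), our family over $\Frac V$ becomes isomorphic to the pullback of some $\X_i$ over an extension of degree at most $c$. This extension is tame, so it is generated by a root of $\pi$. After enlarging $K$, the family therefore has a smooth polarized model over $V$. Its special fiber has trivial canonical bundle and so is not ruled. By the Matsusaka--Mumford theorem \cite{MM}, the Galois descent datum extends to the model, which then descends to $\oo_{S',\eta}$.

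Gluing gives a family over an open subset of $S'$ containing $S'_K$ and $\eta$. We pull it back to $\Spec R$ and replace the polarization by a multiple represented by a line bundle. This gives (1).

By Propositions \ref{charzero}(2) and \ref{chart}(2),(3), a constant multiple $\sigma$ of the form attached to $s$ is regular and nondegenerate at every codimension $1$ point of the smooth locus. This gives (2). By the Fujiki relation, $(s^*)^n$ is dual to $\sigma^n$ up to a constant, which is a unit by Proposition \ref{chart}(3). This gives (3), and then $\ord H\leq2n<p-1$ by Lemma \ref{hasse}.

For (4), the group $H^2(Z_{\ol F},\Z_p)$ is the unit root part of crystalline cohomology. By Proposition \ref{chart}(2), which holds over a finite unramified extension of $\Z_p$, an open subgroup acts on it through $\chi$. The Artin--Schreier sequence and Proposition \ref{chart}(3) show that the $n$-th power of a generator generates $H^{2n}(Z_{\ol F},\Z_p)$. This group is torsion-free since $H^{2n-1}(Z,\oo_Z)=0$.
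\end{proof}

\section{Frobenius traces and finite generation}\label{fg}

This section takes place in characteristic $p$. Let $R_0=k[[t_1,\dots,t_N]]$ and $F$ be as in the introduction. Let $Z$ be a smooth, geometrically connected, projective $F$-variety of dimension $d\geq1$ with a nowhere vanishing $d$-form $\Omega$. We assume that its Hasse invariant $H$ lies in $R_0$ and that
\[
\delta:=\frac{\ord H}{p-1}<1.
\]
Let $Q=\bigoplus_{m\geq0}H^0(Z,\LL^m)$, where $\LL$ is ample and $Q$ is generated by $Q_1$. Put $E=\Frac Q$ and $D=N+d+1$. The letter $q$ always denotes $p^e$, so that $[E:E^q]=q^D$.

The punctured cone $C=\Spec Q\setminus V(Q_+)$ is a $\mathbb G_m$-torsor over $Z$. Let $\Theta$ be the product of $\Omega$, the invariant form on the fibers of this torsor, and $dt_1\wedge\dots\wedge dt_N$. It is homogeneous of degree $0$, and it generates the absolute $D$-forms on $C$. Using the Cartier operator $\mathcal C$, define $\tau\colon E\to E$ by
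\[
\mathcal C(a\Theta)=\tau(a)\Theta.
\]
Then $\tau(a^pb)=a\tau(b)$ and $\tau(Q_m)\subset Q_{m/p}$, where $Q_{m/p}=0$ if $p\nmid m$.

Let $\tau_0\colon R_0\to R_0$ be defined in the same way from $dt_1\wedge\dots\wedge dt_N$. The relative Cartier operator of $Z/F$ is dual to Frobenius on $H^d(Z,\oo_Z)$. Hence
\begin{equation}\label{base}
\tau^e(g)=\tau_0^e\bigl(H^{(q-1)/(p-1)}g\bigr)\qquad(g\in R_0).
\end{equation}

\begin{lemma}\label{split}
Let $0\neq g\in R_0$, and suppose that $b:=\ord g+\delta(q-1)$ is less than $q$. Then $\tau^e(\rho g)=1$ for some $\rho\in\m^{N(q-1)-b}$. In particular, for fixed $g$ such a $\rho$ exists for all large $e$.
\end{lemma}

\begin{proof}
The series $H^{(q-1)/(p-1)}g$ contains a monomial $t^\lambda$ of degree $b$. For $\rho=\prod_it_i^{q-1-\lambda_i}$, formula \eqref{base} shows that $\tau^e(\rho g)$ is a unit $u$. Replace $\rho$ by $u^{-q}\rho$.
\end{proof}

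\begin{lemma}\label{absorb}
Let $B\subset Q$ be a finitely generated graded $R_0$-subalgebra with $B\otimes F=Q$. For every nonzero $b\in B$, the $B$-module $J=\sum_{e\geq0}\tau^e(bB)$ contains $B_+$.
\end{lemma}

\begin{proof}
The ideal $J\otimes F$ of $Q$ is nonzero and stable under $\tau$. The scheme $C$ is regular and connected, and $\tau$ generates $\mathcal Hom(\mathrm{Frob}_*\oo_C,\oo_C)$. Since regular $F$-finite rings are strongly $F$-regular, $J\otimes F$ is the unit ideal on $C$. So it contains $Q_{\geq m}$ for some $m$. The ideal $B_{\geq m}$ is finitely generated, so $gB_{\geq m}\subset J$ for some $0\neq g\in R_0$. If $a\in B_+$ is homogeneous and $e$ is large, Lemma \ref{split} gives $a=\tau^e(\rho ga^q)\in J$.
\end{proof}

\begin{prop}\label{finite}
Let $A\subset Q$ be a graded subalgebra with $A_0=R_0$, such that each $A_m$ is a finite $R_0$-module spanning $Q_m$. Suppose that
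\begin{enumerate}
\item[(i)] there is $0\neq g\in R_0$ with $g^mA_m\subset R_0[A_1]$ for all $m$;
\item[(ii)] $\tau(A)\subset A$.
\end{enumerate}
Then $A$ is a finitely generated $R_0$-algebra.
\end{prop}

\begin{proof}
Let $y=(y_1,\dots,y_M)$ consist of $t_1,\dots,t_N$ and of generators of $A_1$. Write $A^p[y]$ for the subring generated by $y$ and the $p$-th powers in $A$.

\emph{Step 1. There is $0\neq g\in R_0$ with $gA\subset A^p[y]$.}

Let $z=(z_1,\dots,z_D)$ consist of $t_1,\dots,t_N$ and $d+1$ of the generators of $A_1$. Write $dz_1\wedge\dots\wedge dz_D=J_z\Theta$ with $J_z\in Q_{d+1}$. The $J_z$ have no common zero on $C$, because $C$ is smooth over $F$. If $J_z\neq0$, then $z$ is a $p$-basis of $E$. Expanding $a\in E$ in this basis gives
\[
J_z^p\,a=\sum_{0\leq\lambda_i<p}\tau\bigl(J_z\,a\,z^{p-1-\lambda}\bigr)^pz^\lambda.
\]
Clear denominators and use (ii). We obtain homogeneous $f_1,\dots,f_l\in A$ without common zeros on $C$ such that $f_iA\subset A^p[y]$.

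Let $\mathfrak a=(f_1,\dots,f_l)\subset A$. Then $\mathfrak aQ\supset Q_j$ for some $j\geq1$. After replacing the element $g$ in (i) by a multiple, we have
\[
g^mA_m\subset\mathfrak a^{\lfloor m/j\rfloor}\qquad\text{for all }m.
\]
We now argue as in the tight closure proof of the Brian\c con--Skoda theorem \cite{HH}. Let $a\in A_m$ with $m\geq lj$, and put $i=\lceil ljq/m\rceil$. Then $i\leq q$ and $mi\leq ljq+m$. As $g^{mi}a^i\in\mathfrak a^{lq}$, we get
\[
g^m(g^{lj}a)^q\in\mathfrak a^{lq}\subset(f_1^q,\dots,f_l^q).
\]
For large $e$ choose $\rho$ with $\tau^e(\rho g^m)=1$. Applying $\tau^e(\rho\,\cdot\,)$ gives $g^{lj}a\in\mathfrak a\subset A^p[y]$. In degrees $m<lj$ we have $g^{lj}A_m\subset R_0[A_1]\subset A^p[y]$. This proves Step 1. From now on $g$ denotes the element it provides.

\emph{Step 2. Matrix roots.}

For $\nu\geq0$ put
\[
Q\langle\nu\rangle=Q\bigl[Y_1^{1/p^\nu},\dots,Y_M^{1/p^\nu}\bigr]/(Y_1-y_1,\dots,Y_M-y_M),
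\]
graded by $\deg Y_i=\deg y_i$. This ring, which need not be reduced, is free over $Q$. A basis is given by the monomials $Y^\mu$ with $0\leq\mu_i<1$, and their degrees lie in $[0,M]$. Their $A$-span is a subring $A\langle\nu\rangle$.

By Step 1, each element of $g^{-1}A=g^{-p}(g^{p-1}A)$ has the form $\sum_\lambda(b_\lambda/g)^py^\lambda$ with $b_\lambda\in A$. The $p$-th power map is additive. Hence every homogeneous element of $g^{-1}A\langle\nu\rangle$ has a homogeneous $p$-th root in $g^{-1}A\langle\nu+1\rangle$.

Fix $0\neq a\in A_m$ and put $r=p^\nu$. Taking successive roots, we find a homogeneous $\alpha\in Q\langle\nu\rangle$ such that
\[
\alpha^r=a,\qquad\alpha,\alpha^p,\dots,\alpha^{p^{\nu-1}}\in g^{-1}A\langle\nu\rangle.
\]
Expanding exponents in base $p$ shows that $\alpha^i\in g^{-p\nu}A\langle\nu\rangle$ for all $i\geq0$. Let $\Phi$ be the matrix of multiplication by $\alpha$, and $s$ its size. Then $\Phi^r=aI$, and for $i\geq0$
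\begin{equation}\label{entries}
\text{the entries of $\Phi^i$ lie in $g^{-p\nu}A$ and have degree at most $im/r+M$.}
\end{equation}
What matters is that the exponent of $g$ grows only like $\log r$.

\emph{Step 3. A vanishing determinant.}

Put $\nu=eD+1$, so that $r>q^D$. Choose $e$ so large that $p\nu\ord g+\delta(q-1)<q$. These choices do not depend on $a$. By Lemma \ref{split} there is $\rho\in R_0$ such that the map
\[
\varphi\colon E\to E,\qquad\varphi(b)=\tau^e(\rho g^{p\nu}b)
\]
satisfies $\varphi(1)=1$. It sends $g^{-p\nu}A$ into $A$ and divides degrees by $q$.

Suppose $m>rM$. Applying $\varphi$ entrywise, form the block matrix
\[
\Xi=\bigl(\varphi(\Phi^{q(i-j)})\bigr)_{0\leq i,j<r}
\]
of size $rs$. Regard $E^s$ as a vector space over $E$ through $q$-th powers. It has dimension $sq^D$, and $(u,u')\mapsto\varphi(\sum_ku_ku'_k)$ is a bilinear form on it. The entries of $\Xi$ are the values of this form on the rows of the $\Phi^{qi}$ and the columns of the $\Phi^{-qj}$. So $\Xi$ has rank at most $sq^D<rs$, and $\det\Xi=0$.

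Put $B=R_0[A_1,\dots,A_{m-1}]$. The diagonal blocks of $\Xi$ are identity matrices. For $0<k<r$, the entries of $\varphi(\Phi^{qk})$ lie in $A$ and have degree at most $m-m/r+M<m$, by \eqref{entries}. So the blocks below the diagonal have entries in $B$. For $i<j$ we have
\[
\varphi(\Phi^{q(i-j)})=a^{-1}\varphi(\Phi^{q(r+i-j)}),
\]
so the blocks above the diagonal have entries in $a^{-1}B$. Therefore
\[
0=\det\Xi=1+b_1a^{-1}+\dots+b_{rs}a^{-rs}\qquad(b_i\in B),
\]
and $a$ is integral over $B$.

By induction on $m$, the ring $A$ is integral over $R_0[A_1,\dots,A_{rM}]$. The latter is an excellent domain with fraction field $E$. Hence $A$ is finite over it.
\end{proof}

\begin{prop}\label{sing}
In the situation of Proposition \ref{finite}, the scheme $\Proj A$ is strongly $F$-regular, and its fiber over $\m$ has dimension $d$. If $H$ is a unit, this fiber is Frobenius split.
\end{prop}

\begin{proof}
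Lemma \ref{absorb} with $B=A$ shows that $A[1/a]$ is strongly $F$-regular for every nonzero homogeneous $a\in A_+$. So is its degree $0$ part, which is a direct summand.

The map $\tau$ acts on the structure sheaf of $\Proj A$. Let $(O,\mathfrak n)$ be the local ring at a generic point of the closed fiber, and $j=\dim O$. By Lemma \ref{split}, $\tau^e(\rho)=1$ for some $\rho\in\m^{(N-\delta)(q-1)}$. In particular $\rho\notin\mathfrak n^{[q]}$. After an extension of the residue field, $\mathfrak n$ has a reduction generated by $j$ elements. Hence $\mathfrak n^{jq+j_0}\subset\mathfrak n^{[q]}$ with $j_0$ independent of $q$. Letting $q$ grow gives $j\geq N-\delta$, so $j\geq N$. Since $\Proj A$ is integral of dimension $N+d$, the fiber has dimension $d$.

If $H$ is a unit, the map $b\mapsto\tau(H^{-1}(t_1\cdots t_N)^{p-1}b)$ sends $1$ to $1$ and preserves $\m A$. It induces a Frobenius splitting of the fiber.
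\end{proof}

\section{Purity for families with trivial canonical bundle}\label{secpurity}

We keep the notation of Theorem \ref{purity}. Replace $\LL$ by a power, so that the direct images of its powers are locally free, commute with base change, and form an algebra generated in degree $1$. Put
\[
A=\bigoplus_{m\geq0}H^0(\X,\LL^m).
\]
This is a normal domain with $A_0=R$, and each $A_m$ is a finite reflexive $R$-module. Hence $\ol A=A/\pi A$ embeds in the ring $Q$ of Section \ref{fg}, and $\ol A\otimes F=Q$. We check the two hypotheses of Proposition \ref{finite} for $\ol A$.

\begin{lemma}\label{growth}
There is $g\in R\setminus\pi R$ with $g^mA_m\subset R[A_1]$ for all $m$.
\end{lemma}

\begin{proof}
Choose $l_0,\dots,l_d\in A_1$ without common zeros on $Z$. Then $P=R[l_0,\dots,l_d]$ is a polynomial ring, and $A\otimes R_{(\pi)}$ is finite over $P\otimes R_{(\pi)}$. So there is $g_1\in R\setminus\pi R$ such that $g_1A_1$ is integral over $P$.

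Let $a\in A_m$. For each height $1$ prime $\mathfrak q$ of $R$, the algebra $A\otimes R_{\mathfrak q}$ is generated in degree $1$. Hence $g_1^ma$ is integral over $P\otimes R_{\mathfrak q}$. The coefficients of its minimal polynomial lie in $\bigcap_{\mathfrak q}P\otimes R_{\mathfrak q}=P$. Thus $g_1^ma$ lies in the integral closure $P'$ of $P$ in $A$. The $P$-module $P'$ is finite, so $g_2P'\subset R[A_1]$ for some $g_2\in R\setminus\pi R$. Take $g=g_1g_2$.
\end{proof}

We use Bhatt's theorem \cite[Theorem 5.1]{Bh} in the following form. If $(O,\mathfrak n)$ is an excellent normal local domain with $p\in\mathfrak n$, and $O^+$ is an absolute integral closure, then $H^i_{\mathfrak n}(O^+)=0$ for $i<\dim O$.

\begin{lemma}\label{stable}
We have $\tau(\ol A)\subset\ol A$.
\end{lemma}

\begin{proof}
In degree $0$ this is \eqref{base}. Let $a\in A_m$ with $m>0$. Let $B\subset A$ be the normalization of $R[A_1,a]$, and $\ol B=B/\mathfrak p$ its image in $Q$. Let $\mathfrak n$ be the homogeneous maximal ideal of $B$. Then $\dim B_{\mathfrak n}=D+1$ and $\dim\ol B_{\mathfrak n}=D$. We claim that there is $0\neq b\in\ol B$ such that
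\begin{equation}\label{lift}
\tau^e(b\ol B)\subset\ol A\qquad\text{for all }e\geq0.
\end{equation}
Granting this, the module $J=\sum_e\tau^e(b\ol B)$ is stable under $\tau$ and lies in $\ol A$. It contains $\ol a$ by Lemma \ref{absorb}. So $\tau(\ol a)\in\ol A$, as required.

To prove the claim, note that $B$ and $A$ agree over $U$. So $\Spec B$ contains, as an open subset, the $\mathbb G_m$-torsor over $\X$ attached to $\LL$. The ring of functions of this torsor is $A$, and $\Omega$ gives a generator $\widetilde\Theta$ of its canonical sheaf. By restriction, the canonical module satisfies $\omega_B\subset A\widetilde\Theta$. Since $\pi\in\mathfrak p$, we get
\[
\Hom_B(\mathfrak p,\omega_B)\subset\pi^{-1}A\widetilde\Theta.
\]
Dualizing $0\to\mathfrak p\to B\to\ol B\to0$ gives the residue map
\[
\mathrm{res}\colon\Hom_B(\mathfrak p,\omega_B)\to\omega_{\ol B}\subset E\Theta.
\]
The element $\pi$ is a uniformizer of $B_{\mathfrak p}$, so $\mathrm{res}(\pi^{-1}u\widetilde\Theta)=\ol u\Theta$. Thus the image of $\mathrm{res}$ lies in $\ol A\Theta$.

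Let $I$ be the image of $H^D_{\mathfrak n}(B)\to H^D_{\mathfrak n}(\ol B)$. By local duality, an element of $\omega_{\ol B}$ lies in the image of $\mathrm{res}$ if it pairs to zero with $I$. Here we use that the cokernel of $\mathrm{res}$ is graded, so that it injects into its localization at $\mathfrak n$.

The map $B_{\mathfrak n}\to(\ol B_{\mathfrak n})^+$ factors through $(B_{\mathfrak n})^+$. By Bhatt's theorem, $I$ maps to zero in $H^D_{\mathfrak n}((\ol B_{\mathfrak n})^+)$. Hence $I$ lies in the tight closure of zero. The $F$-finite domain $\ol B_{\mathfrak n}$ has a test element \cite{HH,HH2}, so there is $0\neq b_0\in\ol B$ with
\[
b_0\,\mathrm{Frob}^e(I)=0\qquad\text{for all }e\geq0.
\]
The Cartier operator on $\omega_{\ol B}$ is dual to Frobenius on $H^D_{\mathfrak n}(\ol B)$. Therefore $\mathcal C^e(b_0\omega_{\ol B})$ pairs to zero with $I$, and so lies in $\ol A\Theta$. Any nonzero $b$ with $b\Theta\in b_0\omega_{\ol B}$ satisfies \eqref{lift}.
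\end{proof}

\subsection*{Proof of Theorem \ref{purity}}
By Lemmas \ref{growth} and \ref{stable} and Proposition \ref{finite}, the algebra $\ol A$ is finitely generated. Nakayama's lemma in each degree shows that $A$ is finitely generated. Put $\Y=\Proj A$. It is projective over $R$, it restricts to $\X$ over $U$, and a power of $\LL$ extends to an ample line bundle.

By Proposition \ref{sing}, the scheme $\Y\otimes R_0=\Proj\ol A$ is strongly $F$-regular, hence Cohen--Macaulay. It is a Cartier divisor containing all closed points of $\Y$, so $\Y$ is Cohen--Macaulay. The closed fiber has dimension $d=\dim\Y-\dim R$, and $R$ is regular. Hence $\Y$ is flat over $R$. In particular $\Y\setminus\X$ has codimension at least $2$. The sheaf $\omega_{\Y/R}$ satisfies $S_2$ and is trivial on $\X$, so it is trivial. The last assertion is part of Proposition \ref{sing}. \qed

\begin{prop}\label{canonical}
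In Theorem \ref{purity}, suppose that $k$ is finite, $H$ is a unit, and $H^d(Z_{\ol F},\Z_p)$ is free of rank $1$. Then the Galois action on this module is unramified. Suppose that its Frobenius eigenvalue is a Weil number of weight $d$. Then the geometric closed fiber $X_0$ of $\Y$ is normal and has canonical singularities. Moreover, $H^d(X_0,\Q_p)\to H^d(Y,\Q_p)$ is nonzero for every smooth projective alteration $Y\to X_0$.
\end{prop}

\begin{proof}
The fiber $X_0$ is connected, and it is reduced because it is Frobenius split. So $H^0(X_0,\omega_{X_0})$ is spanned by the nowhere vanishing section $\Omega$, and $H^d(X_0,\oo)$ has dimension $1$. It follows that $H^d(\Y\otimes R_0,\oo)$ is free of rank $1$. Frobenius sends a generator to a generator.

Over the strict henselization of $R_0$, this module has a generator fixed by Frobenius. By the Artin--Schreier sequence, that generator comes from a class with coefficients in $\F_p$. Proper base change now shows that the specialization map
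\[
H^d(X_0,\Z_p)\to H^d(Z_{\ol F},\Z_p)
\]
is nonzero modulo $p$; note that $H^{d+1}$ vanishes on both sides. Hence the map is surjective. So the action on the target is unramified, and $H^d(X_0,\Q_p)$ has an eigenvalue of weight $d$.

Extend $Y\to X_0$ to a proper hypercovering by smooth projective varieties \cite{dJ}. For a smooth projective variety, $H^i(-,\Q_p)$ is the unit root part of crystalline cohomology, and it is pure of weight $i$ \cite{KM}. By cohomological descent, the kernel of $H^d(X_0,\Q_p)\to H^d(Y,\Q_p)$ has weights less than $d$. This proves the last assertion.

Now let $\mu\colon X'\to X_0$ be proper and birational, with $X'$ normal. Taking $Y$ to be an alteration of $X'$, we get $H^d(X',\Q_p)\neq0$. Hence $H^d(X',\oo)\neq0$, and $H^0(X',\omega_{X'})\neq0$ by duality. The trace map $\mu_*\omega_{X'}\to\omega_{X_0}$ is injective, so its image contains $\Omega$. Therefore
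\[
\mu_*\omega_{X'}=\omega_{X_0}.
\]
When $\mu$ is the normalization, this says that the conductor is the unit ideal, so $X_0$ is normal. For general $\mu$ it says that $X_0$ has canonical singularities.
\end{proof}

\section{Proof of the main theorem}\label{proof}

Take $p_0$ and the isomorphism $\ol\Q_p\simeq\C$ as in Section \ref{moduli}. Mark $X_\C$ by one of the lattices $\Lambda$, and let $h$ be the primitive ample class proportional to $\LL$. Since $p\nmid(\LL^{2n})$, we have $p\nmid(h,h)$. We obtain a point of $M_S(\ol\Q_p)$. We enlarge $K$ whenever needed.

\subsection*{Proof of Theorem \ref{main2}}
As $H^2(X_{\ol K},\Q_\ell)$ is potentially unramified, the Kuga--Satake abelian variety has potentially good reduction \cite[Lemma 9.3.1]{An}; see also \cite[Section 5]{Ta}. By (S1), the period of $X$ extends to a point $y\in S(\ol\Z_p)$. Apply Theorem \ref{purity} to the family of Proposition \ref{codimone}. \qed

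\subsection*{Proof of Theorem \ref{main}}
Assume (a). Let $\Y\to\Spec R$ be the family just constructed, and $x$ the reduction of $y$. Since $X$ is ordinary, the crystalline representation $\HH_{p,y}$ has a nonzero unramified subrepresentation. So $\HH_{\cris,x}$ has a slope equal to $0$, and $\Ha(x)\neq0$. By Proposition \ref{codimone}(3), $H$ is a unit, so the closed fiber is Frobenius split.

By Proposition \ref{codimone}(4), the Frobenius eigenvalue on $H^{2n}(Z_{\ol F},\Z_p)$ agrees with that of $\chi^n$ up to a root of unity. It has weight $2n$, so Proposition \ref{canonical} applies. The form $\sigma$ extends across codimension $2$ to the smooth locus of $\Y\to\Spec R$. The extension is closed, and it is nondegenerate because $\sigma^n=\Omega$. The restriction of $\Y$ to $t=0$ is therefore an ordinary minimal model, on which a power of $\LL$ extends to an ample line bundle.

Conversely, let $\X$ be an ordinary minimal model, and put $d=2n$. Since $H^d(X_0,\oo)$ has dimension $1$, the module $H^d(X_0,\Z_p)$ is cyclic. Let $u$ be a generator. It is non-torsion on a smooth alteration, so its Frobenius eigenvalue has weight $d$.

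By proper base change, $u$ is a class on $\X_{\oo_{\C_p}}$. The maps $\Z/p^r\to\oo/p^r$ send it to an element of the free rank $1$ module $H^d(\X_{\oo_{\C_p}},\oo)$. This element is a generator, as one sees on $X_0$. Hence the image of $u$ in $H^d(X_{\ol K},\Q_p)$ spans the first step
\[
H^d(X_{\C_p},\oo)\subset H^d(X_{\ol K},\Q_p)\otimes\C_p
\]
of the Hodge--Tate filtration \cite{Sc}. This line is the $n$-th power of $H^2(X_{\C_p},\oo)$, and $\mathrm{Sym}^nH^2\to H^{2n}$ is injective \cite{Ve}. So the line $H^2(X_{\C_p},\oo)$ is defined over $\Q_p$. The Galois group acts on it through a character whose $n$-th power is unramified of weight $2n$. Thus $X$ is ordinary, and after enlarging $K$ we have an unramified line of weight $2$.

We may assume that the Kuga--Satake variety is semistable. Consider the filtered $(\varphi,\mathsf N)$-module of the primitive part of $H^2$. The line just found and its dual contribute the slopes $0$ and $2$. The remaining subquotient has a single Hodge--Tate weight, so all other slopes are $1$. The operator $\mathsf N$ is skew-adjoint and lowers slopes by $1$. If it were nonzero, the slope $0$ line would lie in both its kernel and its image. The weight-monodromy theorem for the Kuga--Satake variety would then give this line a weight less than $2$, which is false.

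So $\mathsf N=0$. The monodromy operator on $H^1$ of the Kuga--Satake variety lies in the Lie algebra of the spin group, which acts faithfully on the primitive part of $H^2$. It therefore vanishes too. Hence the Kuga--Satake variety has good reduction \cite{CI}, and $H^2(X_{\ol K},\Q_\ell)$ is potentially unramified. \qed

\section{Remarks on smooth reduction}\label{remarks}

\begin{remark}
Singularities must be allowed if the polarization is to remain ample, since already a polarized K3 surface can acquire rational double points. To pass from Theorem \ref{main} to potentially essentially good reduction in the sense of \cite{Ta}, one needs a simultaneous resolution of the minimal model. This is the second step of \cite{KLSV}, where it rests on Namikawa's deformation theory of symplectic varieties. We have not proved an analogue in mixed characteristic.
\end{remark}

\begin{remark}
Ordinarity is not needed to construct the model. It is used only to split the closed fiber and in Proposition \ref{canonical}. We do not know whether the closed fiber in Theorem \ref{main2} is always normal with canonical singularities.
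\end{remark}

\begin{remark}
The hypotheses $b_2\geq5$, $p>p_0$ and $p\nmid(\LL^{2n})$ enter through Section \ref{moduli}, which supplies the family in codimension $1$ and the bound on its Hasse invariant. The constant $p_0$ is not explicit, because it depends on models of the varieties in Lemma \ref{test}. Theorem \ref{purity} holds for every $p$ and every ramification index.
\end{remark}

\end{document}
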